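\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Prob}{\mathbb P}
\newcommand{\SL}{SL(2,\R)}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ent}{\mathsf H}
\newcommand{\Inf}{\mathsf I}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Genericity on self-similar sets]{Every flat surface is Birkhoff and Oseledets generic in almost every direction of a self-similar set}
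\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chaika and Eskin showed that every flat surface is Birkhoff and Oseledets generic in Lebesgue almost every direction. We prove the same for self-similar measures of arbitrarily small dimension, with no separation condition, provided the contraction ratios avoid an explicit countable set. All rational ratios are allowed, so the middle-third Cantor measure is included. The main step is a classification of stationary measures for finitely supported upper triangular random walks on strata.
\end{abstract}
\maketitle

\section{Introduction}

\head{Flat surfaces and affine measures.}
Let $\cH_1(\alpha)$ be a stratum of Abelian differentials of genus $g$ and area one. We replace it by a finite cover which is a manifold; our statements descend from the cover. Period coordinates are pairs $(a,b)\in H\oplus H$, where $H$ is the real cohomology of the surface relative to the zeros, and $a,b$ are the real and imaginary parts of the differential. The area is the intersection number $\langle a,b\rangle$. Put
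\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix},
\]
and let $U=\{u_s\}$, $P=\{g_tu_s\}$.

By \cite{EMM}, each $\SL$-orbit closure is an \emph{affine invariant submanifold} $\cM$. This is a closed immersed submanifold, given locally by a subspace $T\oplus T\subset H\oplus H$. It supports an ergodic invariant probability measure $\nu_\cM$, its \emph{affine measure}, and its self-intersection locus is closed and null. There are countably many such $\cM$ \cite[Proposition 2.16]{EMM}, and every ergodic $P$-invariant probability measure is affine \cite[Theorem 1.4]{EM}.

\head{Self-similar measures.}
Fix finitely many maps $f_i(s)=\rho_is+c_i$ of $\R$, with $0<\rho_i<1$ and no common fixed point, and probabilities $p_i>0$. The associated self-similar measure is the probability measure $\mu$ with $\mu=\sum p_i(f_i)_*\mu$.

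\begin{definition}
The system $(f_i,p_i)$ is \emph{exceptional} if all the $\rho_i$ are algebraic and $\sum_ip_i\log|\rho_i|_v=0$ at every finite place $v$ of the number field they generate.
\end{definition}

If all ratios equal $\rho$, the system is exceptional exactly when $\rho$ is an algebraic unit. A system with rational ratios is never exceptional, by the product formula. \emph{From now on we assume that the system is not exceptional.} We also fix a $C^1$ map $\psi:\R\to\R$ with nowhere vanishing derivative. Taking $\psi(s)=s$ or $\psi(s)=\arctan s$ makes $\mu$ the law of the angle or of the slope.

\head{The Birkhoff theorem.}

\begin{theorem}\label{thm:B}
Let $x\in\cH_1(\alpha)$ be arbitrary and let $\cM=\overline{\SL x}$. For $\psi_*\mu$-almost every $\theta$ and every $\varphi\in C_c(\cH_1(\alpha))$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\varphi(g_tr_\theta x)\,dt=\int\varphi\,d\nu_\cM .
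\]
\end{theorem}

\begin{remark*}
Lebesgue measure on an interval is self-similar with ratio $1/2$, so this contains \cite[Theorem 1.1]{CE}. Al-Saqban, Apisa, Erchenko, Khalil, Mirzadeh and Uyanik \cite{Six} improved that theorem by showing that the directions where a given average deviates by a given amount have Hausdorff dimension less than one. This gives genericity for measures of full dimension. No smaller lower bound on the dimension can suffice by itself, because directions with bounded geodesics form a set of dimension one \cite{KW}. Recurrence in strata along fractal sets of directions was studied in \cite{MW,Kh}. For tori see \cite{EFS,HS}. For tori and Veech surfaces, Birkhoff genericity of self-similar slopes is due to Simmons and Weiss \cite{SW}, with no condition on the ratios.
\end{remark*}

\head{The Oseledets theorem.}
Let $A(h,x)$ be the Kontsevich--Zorich cocycle, that is, parallel transport of absolute cohomology from $x$ to $hx$. We measure it in the Hodge norm.

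\begin{theorem}\label{thm:O}
Let $x$ and $\cM$ be as above, and let $\lambda_1\ge\dots\ge\lambda_{2g}$ be the Lyapunov exponents of $\nu_\cM$. For $\psi_*\mu$-almost every $\theta$, the singular values $\sigma_1(t)\ge\dots\ge\sigma_{2g}(t)$ of $A(g_t,r_\theta x)$ satisfy
\[
\lim_{t\to\infty}\tfrac1t\log\sigma_i(t)=\lambda_i\qquad(1\le i\le 2g).
\]
\end{theorem}

This extends part I of \cite[Theorem 1.2]{CE}. The other parts, namely the existence of the limit matrix and of the Lyapunov filtration, follow from it by linear algebra \cite{GM}.

\head{Stationary measures.}
Put $\tau_i=-\frac12\log\rho_i$ and $h_i=g_{\tau_i}u_{c_i}$. A measure $\nu$ is \emph{stationary} if $\nu=\sum p_i(h_i)_*\nu$. Both theorems rest on the following.

\begin{theorem}\label{thm:S}
Every stationary probability measure on $\cH_1(\alpha)$ is a convex combination of affine measures.
\end{theorem}

\begin{remark*}
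The random walks treated in \cite{EM,CE} are absolutely continuous. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} prove invariance of stationary measures for finitely supported walks when no invariant subbundle of the tangent bundle has a negative sum of exponents. For $P$-invariant measures the analogous hypothesis follows from subharmonicity of the Hodge norm. That argument does not apply to our walks, and we use the integrality of the cocycle instead.
\end{remark*}

\begin{remark*}
One would like these theorems for exceptional systems too. We do not prove this, and we know no counterexample. Our hypothesis enters the proof only in \S\ref{ss:end}.
\end{remark*}

We use two further results.

\begin{theorem}[Forni \cite{Fo}]\label{thm:forni}
We have $\|A(h,x)\|\le\|h\|$. For every ergodic $g_t$-invariant probability measure, the extreme exponents $\pm1$ are simple.
\end{theorem}

These two exponents occur in the span of $a$ and $b$. They remain simple on $H$, where the additional exponents vanish.

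\begin{theorem}[Filip \cite{Fi}]\label{thm:filip}
Over $\cM$, each exterior power of the Hodge bundle is an orthogonal sum of $\SL$-invariant subbundles which have no nontrivial proper measurable invariant subbundle. The summands are continuous off the self-intersection locus.
\end{theorem}

On $H$ and $H\oplus H$ we also use the continuous norm of \cite{AGY}, given by $\|v\|_x=\sup_\sigma|v(\sigma)|/|\sigma|$ over the saddle connections $\sigma$ of $x$. Parallel transport from $x$ to $hx$ changes it by a factor at most $\|h\|$, and $h$ is $\|h\|^2$-Lipschitz for the associated distance $d$.

\subsection{Outline of the proofs}
In \S\ref{s:walk} we deduce from Theorem~\ref{thm:S} Birkhoff and Oseledets theorems for the random walk, following the plan of \cite{BQIII,CE}. In \S\ref{s:flow} we pass to the flow, as in \cite{SW}.

Theorem~\ref{thm:S} is proved in \S\ref{s:rigid} by establishing $U$-invariance. We condition on data, called labels, which retain only $o(n)$ information about the first $n$ steps of the walk. For a suitable label, the conditional measures on unstable leaves are invariant measures on orbits of unipotent affine groups. Suppose these orbits are not $U$-invariant. Different words often lead to the same subsequent itinerary, and this produces integer matrices which almost move the orbit along $U$ by prescribed amounts. These amounts are close to the values of a fixed polynomial at the matrices, which forces the system to be exceptional.

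Obtaining invariance from points with equal leafwise measures is an idea we take from \cite{Li,BQ}. The induction on unipotent affine orbits and the linearization of the space of such orbits are modeled on \cite{EM}. The entropy estimates along the Lyapunov flag are in the spirit of \cite{LY}.

\subsection{Applications}
Since $x$ is arbitrary, Theorems~\ref{thm:B} and~\ref{thm:O} apply to the unfolding of every rational polygon, for almost every slope in the middle-third Cantor set. Also, Theorem~\ref{thm:Bwalk} below shows that if $t>0$ and $e^{2t}$ is not an algebraic unit, then the semigroup generated by $g_t$ and $g_tu_1$ has the same orbit closures as $\SL$.

\section{Random walks}\label{s:walk}

In this section we assume Theorem~\ref{thm:S}. Let $\omega_1,\omega_2,\dots$ be independent letters with law $(p_i)$. Write $\omega|n=\omega_1\cdots\omega_n$ and $\tau=\sum p_i\tau_i$. For a word $w=w_1\cdots w_n$, define $\rho_w,c_w$ by $f_{w_1}\circ\dots\circ f_{w_n}(s)=\rho_ws+c_w$, and put $\tau_w=-\frac12\log\rho_w$ and $h_w=h_{w_n}\cdots h_{w_1}$. The variable $s_n=\lim_m c_{\omega_{n+1}\cdots\omega_m}$ has law $\mu$. Since $u_sh_i=g_{\tau_i}u_{f_i(s)}$,
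\begin{equation}\label{eq:track}
h_w=g_{\tau_w}u_{c_w},\qquad u_{s_n}h_{\omega|n}=g_{\tau_{\omega|n}}u_{s_0}.
\end{equation}
By \cite[Proposition 2.2]{FL} there is $\kappa>0$ such that
\begin{equation}\label{eq:frost}
\mu([s,s+\epsilon])=O(\epsilon^\kappa)\quad\text{uniformly in }s.
\end{equation}
As $c_{\omega|L}$ is exponentially close to $s_0$, it follows that for each $\epsilon>0$,
\begin{equation}\label{eq:expand}
\Prob\big(\|v_1+c_{\omega|L}v_2\|<e^{-\epsilon L}(\|v_1\|+\|v_2\|)\big)\to0\qquad(L\to\infty),
\end{equation}
uniformly over vectors $v_1,v_2$ in any normed space.

An \emph{approximate trajectory} of $x$ is a sequence $x_n=k_nx$, where $k_n\in\SL$ is a function of $\omega|n$ and $k_nk_{n-1}^{-1}-h_{\omega_n}\to0$ uniformly in $\omega$. Fix one, let $\cM=\overline{\SL x}$, and let $C$ bound all $\log\|k_nk_{n-1}^{-1}\|$ and $\log\|h_i\|$.

\subsection{A Birkhoff theorem for the walk}

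\begin{theorem}\label{thm:Bwalk}
Almost surely, $\frac1N\sum_{n\le N}\delta_{x_n}\to\nu_\cM$.
\end{theorem}

The next lemma controls both the cusp and the smaller submanifolds. Put $\vartheta(t)=\min(1,\max(0,t-1))$.

\begin{lemma}\label{lem:drift}
Let $z_n,\beta_n$ be functions of $\omega|n$, with $|z_{n+1}-z_n|\le C'$ and $\beta_n$ bounded. Suppose that $\mathbb E(z_{n+L}-z_n\mid\omega|n)\le\beta_n$ whenever $n,z_n\ge R_0$. Then almost surely, for all integers $R\ge R_0$,
\[
\liminf_{N\to\infty}\frac1N\sum_{n\le N}\vartheta(z_n/R)\beta_n\ge-(C'L)^2/R .
\]
\end{lemma}

\begin{proof}
Let $F(z)=\int_0^z\vartheta(t/R)\,dt\ge0$. For $n\ge R_0$, the conditional expectation of $F(z_{n+L})-F(z_n)$ is at most $\vartheta(z_n/R)\beta_n+(C'L)^2/R$. The sums of these increments telescope, so they are bounded below. Apply the strong law for bounded martingale differences in each residue class modulo $L$.
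\end{proof}

\begin{lemma}\label{lem:tight}
Almost surely the measures $\frac1N\sum_{n\le N}\delta_{x_n}$ are tight.
\end{lemma}

\begin{proof}
A \emph{complex} $K$ is a nonempty union of saddle connections with disjoint interiors and of the triangles they bound. Their number $|K|$ is at most a constant $m$ depending on the stratum. Let $l(K)$ be the greatest length of a saddle connection in $\partial K$. We use the following fact (\cite[\S6]{EMa}; see also \cite[Proposition 5.2]{Do}). If a saddle connection of length at most $l$ crosses $\partial K$, and $l(K)\le l$, then there is a complex $K'$ with
\[
|K'|>|K|,\qquad l(K')=O(l),\qquad \operatorname{area}K'\le\operatorname{area}K+O(l^2).
\]

Choose $L$ large, then $\Lambda$ large, and set
\[
z(y)=\max\{\Lambda|K|-\log l(K):\ K\text{ a complex on }y,\ \operatorname{area}K\le|K|/(2m)\}.
\]
The sublevel sets of $z$ are relatively compact, and $|z(hy)-z(y)|\le\log\|h\|$. For a word $w$ of length $L$, the maximum at $h_wy$ is attained by a complex whose value at $y$ is within $2CL$ of $z(y)$. Call such complexes competitive.

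Suppose $z(y)$ is large. Two competitive complexes with the same $|K|$ have values of $l(K)$ within a factor $e^{2CL}$. Their boundaries cannot cross, since $K'$ would then be admissible and have value greater than $z(y)$. So at most $m^2$ saddle connections lie in boundaries of competitive complexes. By \eqref{eq:expand}, with probability close to one $h_w$ expands all of them by at least $e^{\tau L/2}$, and then $z(h_wy)\le z(y)-\tau L/2$. Thus Lemma~\ref{lem:drift} applies to $z_n=z(x_n)$ with $\beta_n=-\tau L/4$. It shows that $\{n:z_n\ge2R\}$ has upper density $O(1/R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Bwalk}]
For $\varphi\in C_c$, the variables $\varphi(x_n)-\sum p_i\varphi(h_ix_{n-1})$ are bounded martingale differences up to $o(1)$. So almost surely every limit measure $\nu$ is stationary. By Lemma~\ref{lem:tight} and Theorem~\ref{thm:S}, it is a convex combination of measures $\nu_\cN$ with $\cN\subset\cM$.

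Fix $\cN\subsetneq\cM$ and put $z_n=-\log d(x_n,\cN)$. This is finite, with increments at most $2C$. Locally $\cN$ is given by $T\oplus T$ with $a,b\in T$. By Theorem~\ref{thm:forni}, the exponents of $\nu_\cN$ on $H/T$ exceed $-1$. So by \eqref{eq:track} there is $c>0$ with the following property. For $y$ of law $\nu_\cN$ and $w=\omega|L$, with probability tending to one as $L\to\infty$,
\begin{equation}\label{eq:normal}
e^{\tau_w}\|v\|_{h_wy}\ge e^{3cL}\|v\|_y\qquad\text{for all }v\in H/T .
\end{equation}

Fix $\epsilon$ small compared with $c/C$. Take a compact set $K_0\subset\cN$ of measure greater than $1-\epsilon^3$ which avoids the self-intersections. Near $K_0$, the distance to $\cN$ is comparable to the norm of $(a,b)$ modulo $T\oplus T$. For large $L$ there is a compact $K\subset K_0$ with $\nu_\cN(K)>1-\epsilon$ such that, for each $y\in K$, both \eqref{eq:normal} and $h_wy\in K_0$ hold with probability greater than $1-\epsilon$. By \eqref{eq:expand}, each $y$ in an open neighborhood $O$ of $K$ satisfies $d(h_wy,\cN)\ge e^{cL}d(y,\cN)$ with probability greater than $1-2\epsilon$.

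Apply Lemma~\ref{lem:drift} with $\beta_n=-cL/2$ if $x_n\in O$ and $\beta_n=2CL$ otherwise, and let $R\to\infty$. Almost surely, every limit measure satisfies
\[
c\,\nu(K)\le4C\,\nu(\cN\setminus K).
\]
Hence $\nu|_\cN$ is not a positive multiple of $\nu_\cN$. This holds simultaneously for the countably many $\cN\subsetneq\cM$. Applying it to a component of $\nu$ of least dimension shows that $\nu=\nu_\cM$.
\end{proof}

\subsection{An Oseledets theorem for the walk}

\begin{theorem}\label{thm:Owalk}
Almost surely, $\frac1n\log\|\wedge^jA(k_n,x)\|\to\tau(\lambda_1+\dots+\lambda_j)$ for all $j$.
\end{theorem}

\begin{proof}
We use the method of Furstenberg and Kifer \cite{FK}; compare \cite{BEW}. Let $V$ be a summand in Theorem~\ref{thm:filip}, with top exponent $\lambda_V$, and write $A$ for the cocycle on $V$. The point $x$ lies off the self-intersection locus, because its orbit is dense. It suffices to show that $\frac1n\log\|A(k_n,x)v\|\to\tau\lambda_V$ almost surely, for each nonzero $v\in V(x)$.

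By Theorem~\ref{thm:Bwalk} and the martingale strong law, each limit point of this sequence has the form
\[
\int\sum_ip_i\log\frac{\|A(h_i,y)v'\|}{\|v'\|}\,d\hat\nu(y,[v']),
\]
where $\hat\nu$ is a stationary lift of $\nu_\cM$ to the projectivization of $V$. For ergodic $\hat\nu$ this integral is the almost sure growth rate of a $\hat\nu$-typical vector, so it is at most $\tau\lambda_V$. Suppose it is smaller for some ergodic lift. Then
\[
F(y)=\{v'\in V(y):\ \limsup_n\tfrac1n\log\|A(h_{\omega|n},y)v'\|<\tau\lambda_V\text{ almost surely}\}
\]
is a nonzero measurable subbundle. We have $A(h_i,y)F(y)\subset F(h_iy)$, with equality almost everywhere since $h_i$ preserves $\nu_\cM$. The stabilizer of a measurable subbundle in $\SL$ is closed. Since the $f_i$ have no common fixed point, the group generated by the $h_i$ contains a dense subgroup of $U$. So $F$ is $U$-invariant.

Let $V^<(y)$ consist of the vectors whose upper growth rate along $g_ty$ is less than $\lambda_V$. It is invariant under lower triangular matrices. By \eqref{eq:track} and $U$-invariance, $F\subset V^<$ almost everywhere. By $U$-invariance again and Fubini's theorem, $F$ is contained in
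\[
F'(y)=\{v':\ A(h,y)v'\in V^<(hy)\text{ for Haar almost every }h\in\SL\}.
\]
Thus $F'$ is a nonzero proper $\SL$-invariant subbundle of $V$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:S}}\label{s:rigid}

Let $\nu$ be an ergodic stationary probability measure. It is enough to show that $\nu$ is $U$-invariant. Indeed, in that case $\nu=\sum p_i(g_{\tau_i})_*\nu$, so $\nu$ is $g_{\tau_1}$-invariant by the Choquet--Deny theorem on $\R$. The average of $(g_t)_*\nu$ over $0\le t\le\tau_1$ is then $P$-invariant, hence a combination of affine measures. These are $U$-ergodic by Mautner's phenomenon. So for almost every $t$, almost all $U$-ergodic components of $(g_t)_*\nu$ are affine, and the theorem follows.

\subsection{Coding and leaves}
Let $(\omega_n,x_n)_{n\in\Z}$ be the stationary ergodic process in which $x_n=h_{\omega_n}x_{n-1}$ has law $\nu$. The letters $\omega_{>n}$ are independent of $y_n=(x_n,\omega_{\le n})$. A subscript $n$ on any object denotes its value at time $n$, and we often omit the subscript $0$. Asymptotic estimates for random variables are meant in probability. We write $\Ent$ for entropy and $\Inf$ for mutual information.

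On the universal cover $\hat\cH$ of the component carrying $\nu$, the periods $(a,b)$ are globally defined. The deck group acts on $H$ through $GL(H_\Z)$ and commutes with the lifted action of $P$. Fix a Euclidean norm on $H$.

Let $B$ be the area one part of a small ball in period coordinates, with $\nu(B)>0$. Choose its radius so that the $\epsilon$-neighborhood of the boundary sphere has measure $O(\epsilon)$. Fix a lift $\hat B$. Lift $x_n$ to $\hat x_n\in\hat B$ when $x_n\in B$, and otherwise put $\hat x_n=h_{\omega_n}\hat x_{n-1}$. The periods of $\hat x_n$ satisfy
\begin{equation}\label{eq:step}
a_n=\rho_{\omega_n}^{-1/2}\gamma_n(a_{n-1}+c_{\omega_n}b_{n-1}),\qquad b_n=\rho_{\omega_n}^{1/2}\gamma_nb_{n-1},\qquad\gamma_n\in GL(H_\Z).
\end{equation}
Here $\gamma_n=I$ unless $x_n\in B$. Comparing with the norm of \cite{AGY}, we see that $\log\|\gamma_n^{\pm1}\|$ is at most a constant times the time since the previous visit to $B$. By Kac's lemma it is integrable. There are $e^{O(k)}$ integer matrices of norm at most $e^k$, so the symbol
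\[
\xi_n=(\omega_n,\gamma_n,1_B(x_n))
\]
has finite entropy.

Regard \eqref{eq:step} as an affine map of the variable $a_{n-1}\in H$. Let $\Phi_n$ be the composition of these maps from time $0$ to time $n$. Let $M_n$ be its linear part, and put $M_{m,n}=M_nM_m^{-1}$. Then $\Phi_na_0=a_n$, and the vector $X_n=a_n+s_nb_n$ satisfies $X_n=M_nX_0$.

By \eqref{eq:track}, suspending the process $u_{s_n}x_n$ gives an ergodic $g_t$-invariant probability measure. By Theorem~\ref{thm:forni}, the cocycle $M_n$ therefore has exponents
\[
2\tau=\chi_1>\dots>\chi_J>\chi_{J+1}=0,
\]
of which the first and last are simple. Let $H=\bigoplus L^j$ be the Oseledets splitting and let $E^j=L^1\oplus\dots\oplus L^j$, $E^0=0$. The flag $(E^j)$ depends only on $\xi_{\le0}$. We have $E^1=\R b$ and $E^J=\{v:\langle v,b\rangle=0\}$. The splitting gives an isomorphism
\[
\iota:H\to\textstyle\bigoplus_jE^j/E^{j-1},
\]
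which depends on the future letters as well. Let $N$ be the group of linear maps of $H$ which preserve the flag and act trivially on each $E^j/E^{j-1}$.

Let $\hat Y$ be the space of pairs $(\hat x,\omega_{\le0})$ with $\hat x\in\hat\cH$, and let $\hat\Prob$ be the Radon measure on it lifted from the law of $y_0$. Our choice of $\hat x_0$ gives a fundamental domain in $\hat Y$. A \emph{leaf} is a connected component of a level set of $(b,\omega_{\le0})$. Leaves are closed, and saturations of open sets are open. A leaf is thus determined by the basic open sets it meets, so the partition into leaves is measurable. Since $B$ is cut from a ball, $\xi_{\le0}$ and $b_0$ determine the leaf of $(\hat x_0,\omega_{\le 0})$.

\begin{lemma}\label{lem:leaf}
There is a conull subset of $\hat Y$ with the following properties. The coordinate $a$ maps the leaf of each of its points diffeomorphically onto $a+E^J$. If two of its points lie on one leaf, then at all sufficiently negative times their trajectories lie in the same translate of the fundamental domain and have the same symbols.
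\end{lemma}

\begin{proof}
By Borel--Cantelli, for large $n$ with $x_{-n}\in B$, the distance from $x_{-n}$ to the boundary sphere exceeds $n^{-2}$. Meanwhile $M_{-n}$ contracts $E^J$ exponentially. Pushing forward the plaques of $\hat B$ gives compatible inverses of $a$ on convex sets exhausting $a_0+E^J$. The union of their images is open and closed in the leaf, which proves the first claim. For two points on one leaf, the same estimate shows that in the far past, whenever either one lies in a lift of $B$, so does the other. This proves the second claim.
\end{proof}

We will twice use the following elementary fact.

\begin{lemma}\label{lem:guess}
Let $\xi$ have finite entropy, let $\mathcal C$ be a $\sigma$-algebra, and let $V$ be a random variable in a separable metric space. For each $\epsilon>0$ there is $\delta>0$ with the following property. Suppose that on an extension of the probability space, $\mathcal D\supset\mathcal C$ and some $\mathcal D$-measurable $\hat V$ satisfies $\Prob(\operatorname{dist}(V,\hat V)>\delta)<\delta$. Then $\Ent(\xi\mid\mathcal D)\le\Ent(\xi\mid\mathcal C,V)+\epsilon$.
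\end{lemma}

\begin{proof}
Choose a finite partition with null boundaries whose cell $\bar V$ containing $V$ satisfies $\Ent(\xi\mid\mathcal C,\bar V)\le\Ent(\xi\mid\mathcal C,V)+\epsilon/2$. For small $\delta$, Fano's inequality gives $\Ent(\bar V\mid\mathcal D)\le\epsilon/2$.
\end{proof}

\subsection{Labels}

\begin{definition}
A \emph{label} is a measurable function $\ell$ of $y_0$, with values in a Borel subset of a Polish space on which $GL(H)$ acts continuously, such that $\ell_1=M_1\ell_0$ and $N$ fixes $\ell_0$.
\end{definition}

The flag is a label. So is $b$, for the action $M\cdot b=|\det M|^{-2/\dim H}Mb$. A pair of labels is a label, and we always include these two among the components of $\ell$. For $0\le j\le J$ put
\[
\cG^j_n=\sigma(\xi_{\le n},\ \ell_n,\ a_n+E^j_n),\qquad\cG_n=\cG_n^J=\sigma(\xi_{\le n},\ell_n).
\]
Then $\cG^j_{n+1}=\cG^j_n\vee\xi_{n+1}$. By stationarity, $\Ent(\xi_{(m,n]}\mid\cG^j_m)=(n-m)\mathsf h_j$, where $\mathsf h_j=\Ent(\xi_1\mid\cG_0^j)$.

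\begin{lemma}\label{lem:forget}
For any label and any integer $K\ge2$, $\Inf(\xi_{(0,n]};\xi_{(n,Kn]}\mid\cG_0)=o(n)$.
\end{lemma}

\begin{proof}
Split the flags at times $0$ and $n$ orthogonally. Let $Q_n$ act as $e^{n\chi_j}$ on the $j$th summand at time $0$. Taking the block diagonal part of $M_n$, we get $M_n\in D_nQ_nN_0$ with $\log\|D_n^{\pm1}\|=o(n)$. Hence $\ell_n=D_nQ_n\ell_0$.

Fix $\epsilon>0$. If $\|D_n^{\pm1}\|\le e^{\epsilon n}$, obtain $\hat D$ by rounding the entries of $D_n$ to multiples of $e^{-3\epsilon n}$. Otherwise let $\hat D=I$. Then $\Ent(\hat D)=O(\epsilon n)$. For $n\le t\le Kn$ put
\[
\hat\ell_t=M_{n,t}\hat DQ_n\ell_0=M_{n,t}(\hat DD_n^{-1})\ell_n .
\]
This is measurable with respect to $\mathcal D_t=\cG_0\vee\hat D\vee\xi_{(n,t]}$.

Let $N^-$ be the stabilizer of the slow flag $(L^j\oplus\dots\oplus L^{J+1})_j$. Its Lie algebra is complementary to that of $N$. So with probability tending to one, $\hat DD_n^{-1}=n^-n^+$ with $n^+\in N_n$, $n^-\in N^-_n$ and $\|n^--I\|\le e^{-\epsilon n}$. As $n^+$ fixes $\ell_n$,
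\[
\hat\ell_t=(M_{n,t}\,n^-M_{n,t}^{-1})\,\ell_t .
\]
The matrix $n^--I$ lies in the Lie algebra of $N_n^-$, on which conjugation has nonpositive exponents. So the matrix in parentheses tends to $I$, uniformly in $t\le Kn$. Since the law of $\ell_t$ does not depend on $t$, we get $\operatorname{dist}(\hat\ell_t,\ell_t)\to0$ in probability, uniformly in $t$.

When $t-n$ is large, $\xi_{(n,t]}$ approximates $\xi_{\le t}$ in the product topology. Lemma~\ref{lem:guess}, with $V=(\xi_{\le t},\ell_t)$, now gives
\[
\Ent(\xi_{(n,Kn]}\mid\cG_0)\le\Ent(\hat D)+\sum_{n\le t<Kn}\Ent(\xi_{t+1}\mid\mathcal D_t)\le O(\epsilon n)+(K-1)n\mathsf h_J+o(n).
\]
Subtract $\Ent(\xi_{(n,Kn]}\mid\cG_n)=(K-1)n\mathsf h_J$ and let $\epsilon\to0$.
\end{proof}

\subsection{Homogeneous conditional measures}
Extend a label to $\hat Y$ equivariantly under the deck group. Disintegrate $\hat\Prob$ over the triple (leaf, $\ell$, $a+E^j$). The conditional measures are Radon and are defined up to scalars. By Lemma~\ref{lem:leaf}, the one through a given point can be written as $a+\eta^j$, where $\eta^j$ is a Radon measure on $E^j$ with $0$ in its support. The following hold almost surely.
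\begin{itemize}
\item[(a)] $\eta^j_1\propto(M_1)_*\eta_0^j$. Indeed, each step of the walk on $\hat Y$ respects these partitions and multiplies $\hat\Prob$ by a constant.
\item[(b)] The conditional measures of $a+\eta^j$ on cosets of $E^{j-1}$ are the measures $a+\eta^{j-1}$ of its typical points.
\item[(c)] The measure $a_0+\eta^j_0$ is $\cG_0^j$-measurable, and the law of $a_0$ given $\cG^j_0$ is its normalized restriction to a set of positive measure. This holds because, by Lemma~\ref{lem:leaf}, only countably many pasts $\xi_{\le0}$ occur on a leaf.
\end{itemize}

Let $N^j$ be the unipotent group of affine maps $v\mapsto nv+v_0$ of $E^j$, with $n\in N$ and $v_0\in E^j$. Call $\eta^j$ \emph{homogeneous} if it is the invariant measure on an orbit of a closed connected subgroup of $N^j$. We recall that such an orbit is an irreducible real algebraic set. It has a polynomial parametrization by some $\R^e$ which carries Lebesgue measure to the invariant measure. Any element of $N^j$ preserving the orbit preserves this measure, because the full stabilizer is again unipotent and so has an invariant measure on the orbit.

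\begin{lemma}\label{lem:key}
Let $1\le j\le J$. If $\eta^{j-1}$ is almost surely homogeneous, then $\iota_*\eta^j$ is a function of $y_0$ alone.
\end{lemma}

We prove this in \S\ref{ss:key}. It has the following consequence.

\begin{proposition}\label{prop:hom}
There is a label for which all the $\eta^j$ are almost surely homogeneous.
\end{proposition}

\begin{proof}
Let $d_j$ be the dimension of the Zariski closure of $\operatorname{supp}\eta^j$. It is constant by (a) and ergodicity, and it cannot increase when a component is added to the label. Choose a label minimizing $\sum d_j$. We argue by induction on $j$, starting from $\eta^0=\delta_0$.

Let $G$ be the closed subgroup of $N^j$ preserving $\eta^j$ up to scalars. Conjugation by $M_{-n}$ carries $G$ to $G_{-n}$ and contracts $N^j$ exponentially. If $G$ were disconnected, the infimum of $\|\log h\|$ over $h\in G$ outside the identity component would be positive and finite, and would tend to zero along the backward trajectory. This contradicts Poincar\'e recurrence. The same argument excludes elements which multiply $\eta^j$ by at least $2$. So $G$ is connected and preserves $\eta^j$.

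By Lemma~\ref{lem:key} and (a), the pair $\ell'$ formed by the flag and the class of $\iota_*\eta^j$ up to scalars is a label. Here we normalize measures by a fixed bump function at $0$ and use the vague topology. Suppose that two typical points $a$ and $a+v$ of the measure $a+\eta^j$ have the same $\ell'$. Their maps $\iota$ differ by an element of $N$, so some element of $G$ takes $0$ to $v$. Hence the $j$th conditional measure for the label $(\ell,\ell')$ is carried by $G\cdot0$. By minimality, $\dim G\cdot0\ge d_j$.

The same then holds for $G\cdot v$, for $\eta^j$-almost every $v$. These orbits are therefore irreducible components of the Zariski closure of the support. So the support is a finite union of disjoint closed orbits. The recurrence argument, applied to the distance from $0$ to the other orbits, shows that there is only one.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{ss:key}

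\head{Linearization.}
The algebraic set $a+\operatorname{supp}\eta^{j-1}\subset H$ is defined by polynomials of some bounded degree. By ergodicity we may take this degree, and the dimension of the space of such polynomials vanishing on the set, to be constant. Let $\zeta$ be the Pl\"ucker line of this space. It lies in a fixed finite-dimensional representation $\mathbf W$ of the affine group of $H$. The line $\zeta_0$ is $\cG^{j-1}_0$-measurable, and $\zeta_n=\Phi_n\zeta_0$.

Let $S_n\subset\mathbf W$ be the span of the support of the law of $\zeta_n$ given $\cG_n^j$. Then $S_1\subset\Phi_1S_0$, and equality holds by stationarity of the dimension. By Lemma~\ref{lem:leaf}, two typical points of $a_0+\eta_0^j$ lie in one atom of $\cG^j_{-n}$ for large $n$. Therefore
\begin{equation}\label{eq:span}
S_0\text{ contains the line $\zeta$ of almost every point of }a_0+\eta^j_0 .
\end{equation}

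For $\mathbf w\in\mathbf W$ let $\mathbf w^\circ$ be its image under translation by $-a_0$, and let $\lambda(\mathbf w)$ be the forward exponent of $\mathbf w^\circ$ under $M_n$. Since $a_n$ is stationary, $\frac1n\log\|\Phi_n\mathbf w\|\to\lambda(\mathbf w)$ in probability. By ergodicity, $\lambda$ takes a constant value $\lambda_*$ on $\zeta_0$.

Take a second copy of the process, denoted with primes, which is conditionally independent of the first over $\cG_0^{j-1}$. We will show that
\begin{equation}\label{eq:same}
\lambda'=\lambda\quad\text{on }S_0 .
\end{equation}

\head{An entropy estimate.}
Fix $\epsilon>0$. Put $m=\lceil(1+\epsilon)n\rceil$ and $\Xi=\xi'_{(0,n]}$. Let $\hat a$ be the point of $a_m+E^j_m$ nearest to the origin. It is $\cG^j_m$-measurable, and $\hat a-a_m$ is bounded in probability. On $E^j/E^{j-1}$ the cocycle has the single exponent $\chi_j>0$. Also $a_0-a_0'\in E^{j-1}_0$. Hence, uniformly for $0\le k\le n$, the point $\Phi'_k\Phi_m^{-1}\hat a$ is within $e^{-\chi_j\epsilon n+o(n)}$ of the coset $a'_k+(E^{j-1}_k)'$.

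The case $k=0$ shows that $\cG_0^{j-1}\subset\bigvee_t\cG^j_t$. Next, apply Lemma~\ref{lem:guess} with $\mathcal C=(\cG^j_k)'$ and with $V$ equal to this coset. Summing over $k$ gives
\[
\Ent(\Xi\mid\cG^j_m)\le n\mathsf h_{j-1}+o(n).
\]
By conditional independence, the entropy of $\Xi$ given the entire first copy is $n\mathsf h_{j-1}$. Thus
\[
\sum_{t\ge m}\Inf(\Xi;\xi_{t+1}\mid\cG_t^j)=o(n).
\]
Let $\bar\zeta$ be any finite-valued function of $\zeta$. For every $l$,
\[
\Inf(\Xi;\bar\zeta_t\mid\cG^j_t)\le\Inf(\Xi;\xi_{(t,t+l]}\mid\cG^j_t)+\Ent(\bar\zeta_0\mid\cG^j_l),
\]
and the last term tends to zero as $l\to\infty$. Averaging over $t$, we find times $t=t(n)\in[m,m+\epsilon n]$ such that
\begin{equation}\label{eq:indep}
\Inf(\Xi;\bar\zeta_t\mid\cG^j_t)\to0 .
\end{equation}

\head{Comparison of exponents.}
Say that some lines in $S$ \emph{$C$-span} $S$ if each unit vector of $S$ is a combination of unit vectors of these lines with coefficients at most $C$. Choose $q$ and $C$ so that $q$ conditionally independent samples of $\zeta_0$ over $\cG^j_0$ $C$-span $S_0$ with probability greater than $1-\epsilon$. Choose $\bar\zeta$ so fine that any lines in $S_0$ with the same values of $\bar\zeta$ then $2C$-span $S_0$.

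Now take $q$ copies of our pair of processes, conditionally independent over $\cG^j_t\vee\Xi$. They share $S_0$, $\Phi_t$ and $\Phi'_n$. Let $\mathbf z_1,\dots,\mathbf z_q$ be unit vectors in their lines $\zeta_0$. By \eqref{eq:indep} and Pinsker's inequality, for large $n$ the lines $\R\Phi_t\mathbf z_i$ $2C$-span $S_t$ with probability greater than $1-2\epsilon$. Each copy has the law of the original pair, so
\[
\|\Phi_t\mathbf z_i\|=e^{\lambda_*t+o(n)},\qquad\|\Phi'_n\mathbf z_i\|=e^{\lambda_*n+o(n)}.
\]
Expand $\Phi_t\mathbf w$ in the vectors $\Phi_t\mathbf z_i$ and apply $\Phi_n'\Phi_t^{-1}$. With probability greater than $1-3\epsilon$ we obtain
\[
\|\Phi'_n\mathbf w\|\le e^{O(\epsilon n)}\|\Phi_t\mathbf w\|\qquad\text{for all }\mathbf w\in S_0 .
\]
Let $n\to\infty$ and then $\epsilon\to0$. This gives $\lambda'(\mathbf w)\le\lambda(\mathbf w)$ for any measurable choice of $\mathbf w\in S_0$. By symmetry, \eqref{eq:same} follows.

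\head{Conclusion.}
By \eqref{eq:same}, the restriction of $\lambda$ to $S_0$ is $\cG_0^{j-1}$-measurable, and in particular is a function of $y_0$. The bundle $S^\circ$ is $M_n$-invariant, so it is the sum of its intersections with the Oseledets spaces of $\mathbf W$. Its forward and backward filtrations both depend only on $y_0$, hence so do these intersections.

Let $\iota,\tilde\iota$ come from two independent futures of the same $y_0$, and put $n_*=\tilde\iota^{-1}\iota\in N$. Then $n_*$ maps one Oseledets splitting of $\mathbf W$ to the other, and it acts trivially on the quotients of the backward filtration. Hence $n_*$ is the identity on $S_0^\circ$. By \eqref{eq:span} and (b), it preserves the support of almost every conditional measure of $\eta^j$ along $E^{j-1}$. These measures are homogeneous, so $n_*$ preserves each of them. Thus $n_*$ preserves $\eta^j$, that is, $\iota_*\eta^j=\tilde\iota_*\eta^j$. \qed

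\subsection{Integer matrices and translations}
Fix the label of Proposition~\ref{prop:hom}, and let $Z=a_0+\operatorname{supp}\eta_0^J$. The event $Z+\R b_0=Z$ is shift invariant. If it has probability one, then every conditional measure is $U$-invariant, and hence so is $\nu$. \emph{We assume from now on that it has probability zero}, and derive a contradiction.

Let $\mathbf V\subset H_\C\times\C$ be the Zariski closure of
\[
\{(t(z+sb_0),\,s):\ z\in Z,\ s,t\in\R\}.
\]
It is irreducible and $\cG_0$-measurable, and it contains $(tX_0,s_0)$ for all $t$.

\begin{lemma}\label{lem:poly}
There are a polynomial $\Theta$ on $\operatorname{End}(H)$ and positive integers $e_1,e_2$, all $\cG_0$-measurable, such that the following holds almost surely for all large $n$. If $\delta\in GL(H_\Z)$, $\|\delta\|\le e^n$, and $k=c_{w'}-c_w$ for words $w,w'$ of length at most $n$, then
\[
|k-\Theta(\delta)|^{e_1}\le e^{e_2n}\operatorname{dist}\big((\delta X_0,s_0+k),\mathbf V\big).
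\]
\end{lemma}

\begin{proof}
Let $\mathbf L$ be the complex algebraic group of pairs $(\delta,k)$ with $\det\delta=\pm1$ for which $(X,s)\mapsto(\delta X,s+k)$ preserves $\mathbf V$. The part of $\mathbf V$ where $\langle X,b_0\rangle=1$ is defined by $X-sb_0\in Z_\C$, where $Z_\C$ is the complex Zariski closure of $Z$. So if $(I,k)\in\mathbf L$ with $k\ne0$, then $Z_\C$ is invariant under $\C b_0$, contrary to our assumption. Thus $(\delta,k)\mapsto\delta$ is injective on $\mathbf L$. An injective homomorphism of complex algebraic groups is a closed embedding. Hence $k=\Theta(\delta)$ on $\mathbf L$ for some polynomial $\Theta$.

Let $F_i$ be finitely many defining equations of $\mathbf V$, homogeneous in $X$. Let $z:\R^e\to Z$ be a polynomial parametrization as above. Put
\[
P_{i,\delta,k}(v,s)=F_i\big(\delta(z(v)+sb_0),\,s+k\big).
\]
Among pairs with $\det\delta=\pm1$, the group $\mathbf L$ is defined by the vanishing of the coefficients of these polynomials. By the Nullstellensatz there is $e_1$ such that, for the pairs in the statement,
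\[
|k-\Theta(\delta)|^{e_1}\le e^{O(n)}\max_i\|P_{i,\delta,k}\|,
\]
where $\|\cdot\|$ is the largest modulus of a coefficient.

For nonzero polynomials $Q$ of bounded degree, the part of a fixed box where $|Q|<\epsilon\|Q\|$ has $\mathrm{Leb}\times\mu$ measure $O(\epsilon^{\kappa'})$ for some $\kappa'>0$. In one variable this follows from \eqref{eq:frost} by factoring $Q$, and in general by induction on the number of variables. By (c), the law of $(z^{-1}(a_0),s_0)$ given $\cG_0$ is absolutely continuous with respect to $\mathrm{Leb}\times\mu$. There are only $e^{O(n)}$ pairs $(\delta,k)$. So by Borel--Cantelli, for large $n$ they all satisfy
\[
\|P_{i,\delta,k}\|\le e^{O(n)}|F_i(\delta X_0,s_0+k)|\le e^{O(n)}\operatorname{dist}\big((\delta X_0,s_0+k),\mathbf V\big).
\]
All choices depend only on $(Z,b_0)$ and can be made measurably.
\end{proof}

Fix an event $\mathcal E\in\cG_0$ of positive probability on which $e_1$, $e_2$ and $\deg\Theta$ are constant. Let $q$ be the number of monomials of degree at most $\deg\Theta$ in the entries of a matrix.

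\begin{proposition}\label{prop:loops}
Fix $R_1,K_1\ge1$. For each $n$, let $0\le t_0,\dots,t_q\le R_1n$ be integers. On $\mathcal E$, outside a set whose probability tends to zero, there are $k\in\R$ and $\delta_0,\dots,\delta_q\in GL(H_\Z)$ such that
\[
|k|\ge e^{-n},\qquad\|M_{t_j}\delta_jM_{t_j}^{-1}\|\le e^{(2\tau+1)n},\qquad|\Theta(\delta_j)-\rho_{\omega|t_j}k|\le e^{-K_1n}.
\]
\end{proposition}

\begin{proof}
Let $K$ be a large integer. Call the given process the trunk, and let $w$ be an independent random word of length $n$. For each $j$, sample a branch. This is a copy of the process, conditioned to have the same $\cG_{t_j}$ as the trunk and to have $w$ as its next $n$ letters. Take the branches to be independent given the trunk and $w$. Each branch has the law of the original process.

Let $\mathcal F$ be generated by the trunk, by $\rho_w$, and by the symbols $\xi_{(t_j+n,t_j+Kn]}$ of the $j$th branch for all $j$. The ratio $\rho_w$ takes polynomially many values. By conditional independence and Lemma~\ref{lem:forget},
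\[
\Inf(w;\mathcal F)\le O(\log n)+(q+1)\,\Inf(\xi_{(0,n]};\xi_{(n,Kn]}\mid\cG_0)=o(n).
\]
Resample $w$ and the branches conditionally on $\mathcal F$, and denote the results with primes. Put $k=c_{w'}-c_w$. For independent words, \eqref{eq:frost} would give $|k|<e^{-n}$ with probability at most $e^{-cn}$, for some $c>0$. For our pair this probability is therefore at most $(\Inf(w;w')+\log2)/(cn)$, which tends to zero.

Fix $j$, and let $M,X,s$ and $M',X',s'$ refer to the two $j$th branches. Put
\[
\delta_j=(M'_{t_j+n})^{-1}M_{t_j+n}.
\]
It lies in $GL(H_\Z)$ because $\rho_w=\rho_{w'}$. The required norm bound holds because the exponents lie in $[0,2\tau]$. For the same reason, $\|\delta_j\|\le e^{(2\tau+1)(R_1+1)n}$.

The two branches have the same matrix from time $t_j+n$ to time $t_j+Kn$. At the latter time $X$ and $X'$ are bounded in probability. The least exponent on $\wedge^2H$ is $\chi_J$, so
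\[
\|X_{t_j+n}\wedge X'_{t_j+n}\|\le e^{-\chi_J(K-1)n+o(n)}.
\]
Since $\|(M'_{t_j+n})^{-1}\|\le e^{o(n)}$, the same bound holds for the distance from $\delta_jX_0$ to $\R X_0'$. Moreover,
\[
s_0'-s_0=\rho_{\omega|t_j}k+O(\max_i\rho_i^{Kn}).
\]
Both branches share $\mathbf V$ and $\Theta$ with the trunk. Thus $(\delta_jX_0,s_0+\rho_{\omega|t_j}k)$ is within $e^{-c'Kn}$ of $\mathbf V$, where $c'>0$ does not depend on $K$. Apply Lemma~\ref{lem:poly} to the branch, with $\lceil(2\tau+1)(R_1+1)n\rceil$ in place of $n$. For $K$ large this gives the last inequality.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:S}}\label{ss:end}
Let $\mathbf v(\delta)\in\Z^q$ be the vector of the monomials of $\delta$. It is nonzero, and $\Theta(\delta)$ is a linear function of it. Conjugating $\delta$ by a fixed matrix changes $\mathbf v(\delta)$ by an invertible linear map.

Fix an integer $R\ge1$. In Proposition~\ref{prop:loops}, suppose that $|t_j-t_*|\le R^jn$ for some time $t_*$ and all $j$. With probability tending to one, the integer matrices $\delta_j^*=M_{t_*}\delta_jM_{t_*}^{-1}$ satisfy
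\[
\log\|\mathbf v(\delta_j^*)\|\le C_1R^jn,
\]
where $C_1$ does not depend on $R$ or $K_1$. Let $j\in[1,q]$ be the first index for which $\mathbf v(\delta_j^*)$ lies in the span of its predecessors. By Cramer's rule there are integers $m_0,\dots,m_j$ with $\sum m_i\mathbf v(\delta_i)=0$ and
\begin{equation}\label{eq:cramer}
0<|m_j|\le e^{C_2R^{j-1}n},\qquad|m_i|\le e^{C_2R^qn},
\end{equation}
where $C_2$ is again independent of $R$ and $K_1$. Then $\sum m_i\Theta(\delta_i)=0$. Dividing by $k$, we obtain
\begin{equation}\label{eq:small}
\Big|\sum_{i\le j}m_i\,\rho_{\omega|t_i}\Big|\le e^{-K_2n},
\end{equation}
where $K_2$ can be made as large as we wish by increasing $K_1$.

\head{The ratios are algebraic.}
Fix a letter $l$. Take $R=1$, $t_*=0$ and $t_i=i$. Restrict to the part of $\mathcal E$ where $\omega_1=\dots=\omega_q=l$, which has a fixed positive probability. For \emph{every} large $n$ we get a nonzero integer polynomial of degree at most $q$ and height at most $e^{C_2n}$, whose value at $\rho_l$ has modulus at most $e^{-K_2n}$.

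We now use Gelfond's criterion, in the form due to Davenport and Schmidt \cite[Theorem 2b]{DS}. It says that a real number $\rho$ is algebraic if, for every large $Y$, some nonzero integer polynomial $Q$ of degree at most $q$ and height at most $Y$ satisfies $|Q(\rho)|\le Y^{-2q}$. Taking $K_2>2qC_2$, we conclude that $\rho_l$ is algebraic.

\head{The finite places.}
Since the system is not exceptional, there is a finite place $v$ with $\Delta=\sum p_i\log|\rho_i|_v\ne0$. Normalize $|\cdot|_v$ to extend a $p$-adic absolute value, and take $R>1+C_2/|\Delta|$. If $\Delta>0$, put $t_*=0$ and $t_i=R^in$. If $\Delta<0$, put $t_*=R^qn$ and $t_i=t_*-R^in$. In both cases the law of large numbers gives
\[
\log|\rho_{\omega|t_i}|_v=\Delta t_*+|\Delta|R^in+o(n).
\]
The sum in \eqref{eq:small} lies in a fixed number field. Its denominator and its conjugates are at most $e^{O(n)}$, with a constant independent of $K_2$. By Liouville's inequality the sum vanishes if $K_2$ is large. The ultrametric inequality then gives
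\[
|m_j|_v\,|\rho_{\omega|t_j}|_v\le\max_{i<j}|\rho_{\omega|t_i}|_v .
\]
Since $|m_j|_v\ge1/|m_j|$, the first bound in \eqref{eq:cramer} yields $|\Delta|(R-1)\le C_2+o(1)$. This contradicts the choice of $R$. Hence $\nu$ is $U$-invariant. \qed

\section{Proof of Theorems~\ref{thm:B} and~\ref{thm:O}}\label{s:flow}

Reflecting $\mu$ if necessary, we may assume that $\psi'>0$. The angle $\theta=\psi(s_0)$ has law $\psi_*\mu$. Put
\[
t_n=\tau_{\omega|n}-\tfrac12\log\psi'(c_{\omega|n}),\qquad k_n=g_{t_n}r_{\psi(c_{\omega|n})},\qquad x_n=k_nx .
\]
Uniformly in $\omega$ and in bounded $s$, we have $\psi(c_{\omega|n}+\rho_{\omega|n}s)-\psi(c_{\omega|n})=e^{-2t_n}(s+o(1))$. Therefore
\begin{equation}\label{eq:rot}
g_{t_n}\,r_{\psi(c_{\omega|n}+\rho_{\omega|n}s)}\,k_n^{-1}=u_s+o(1).
\end{equation}
Also $t_{n+1}-t_n=\tau_{\omega_{n+1}}+o(1)$, and $t_n/n\to\tau$ almost surely. Taking $s=c_{\omega_{n+1}}$ in \eqref{eq:rot} shows that $x_n$ is an approximate trajectory. Taking $s=s_n$ gives
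\[
g_{t_n}r_\theta=(u_{s_n}+o(1))\,k_n .
\]
The $s_n$ and the gaps $t_{n+1}-t_n$ are bounded. So Theorem~\ref{thm:O} follows from Theorem~\ref{thm:Owalk} and the bound $\|A(h,x)\|\le\|h\|$.

For $\varphi\in C_c$ and a word $w$ of length $l$, the variables
\[
\varphi(x_n)\big(1_{\{\omega_{n+1}\cdots\omega_{n+l}=w\}}-p_{w_1}\cdots p_{w_l}\big)
\]
are martingale differences along each residue class modulo $l$. With Theorem~\ref{thm:Bwalk}, this shows that almost surely the pairs $(x_n,\omega_{>n})$ equidistribute for the product of $\nu_\cM$ and the Bernoulli measure. Finally,
\[
\int_{t_n}^{t_{n+1}}\varphi(g_tr_\theta x)\,dt=\int_0^{\tau_{\omega_{n+1}}}\varphi(g_tu_{s_n}x_n)\,dt+o(1).
\]
The integral on the right is a continuous compactly supported function of $(x_n,\omega_{>n})$, with mean $\tau\int\varphi\,d\nu_\cM$. Summing over $n<N$ and dividing by $t_N$ proves Theorem~\ref{thm:B}. \qed

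\end{document}
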